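\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\supp}{supp}

\title{Flag triangulations of $\mathbb{R}P^d$ are much larger than minimal ones}
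\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every flag triangulation of $\R P^d$ has at least $\exp(c\,d^{4/7})$ vertices. A vertex-minimal triangulation has $\exp(d^{1/2+o(1)})$ vertices, so flagness changes the exponent. The bound holds for all triangulations without a non-contractible $3$-cycle. We also show that Lov\'asz's topological bound on the chromatic number of a triangle-free graph on $N$ vertices is $O((\log N)^{7/4})$.
\end{abstract}

\maketitle

\section{Introduction and main results}

The real projective space is the standard test case for the question of how many vertices are needed to triangulate a manifold. Write $m(d)$ for the least number of vertices in a triangulation of $\R P^d$. Its value is known for $d\leq 5$, the last case being $m(5)=24$ \cite{GSY,Chang}. For general $d$, the quadratic lower bound of Arnoux and Marin \cite{AM} stood for a long time against exponential constructions, first that of K\"uhnel \cite{Kuh} and then that of Venturello and Zheng \cite{VZ}. The gap has since been almost closed, from above by Adiprasito, Avvakumov and Karasev and from below by Frick et al.

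\begin{theorem}[\cite{AAK,FHM}]\label{thm: known}
We have
$$\exp\big(\Omega(\sqrt d)\big)\leq m(d)\leq \exp\big((\tfrac12+o(1))\sqrt d\,\log d\big).$$
\end{theorem}

In this article we study \emph{flag} triangulations, in which every clique of the graph is a face. Venturello and Zheng \cite[Section 5]{VZ} raised the problem of making these small, and asked whether polynomially many vertices suffice. Theorem \ref{thm: known} rules this out, but it does not tell us whether flagness has any substantial cost. A flag complex has no non-contractible $3$-cycle, so the problem is also the first case of the discrete systolic problem that goes beyond arbitrary triangulations. The systolic inequalities of Avvakumov, Balitskiy, Hubard and Karasev \cite{ABHK} give bounds that are polynomial in $d$ when the systole is fixed. To our knowledge, no lower bound better than that of Theorem \ref{thm: known} has appeared for flag triangulations. Our main result shows that they obey a different law.

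\begin{theorem}\label{thm: main}
There is an absolute constant $c>0$ such that every flag triangulation $\Delta$ of $\R P^d$ satisfies
$$f_0(\Delta)\geq \exp\big(c\,d^{4/7}\big).$$
The same holds for every triangulation of $\R P^d$ whose graph has no non-contractible $3$-cycle.
\end{theorem}

Thus a flag triangulation has at least $\exp((\log m(d))^{8/7-o(1)})$ vertices. In particular, there is no polynomial $P$ such that every manifold with an $N$-vertex triangulation has a flag triangulation on at most $P(N)$ vertices. We do not claim that the exponent $4/7$ is optimal, and we give no matching construction.

The proof takes place in the double cover and uses only its equivariant index, whose definition is recalled in Section \ref{sec: def}. It applies to every finite group.

\begin{theorem}\label{thm: index}
There is an absolute constant $C$ with the following property. Let $G$ be a nontrivial finite group and let $\Gamma$ be a free $G$-complex on $n$ vertices. If $v$ and $gv$ are at distance at least $4$ in the graph of $\Gamma$ for all vertices $v$ and all $g\neq 1$, then
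$$\ind(\Gamma)\leq C(\log n)^{7/4}.$$
\end{theorem}

Consequently, a flag triangulation of a $d$-dimensional spherical space form with fundamental group $G\neq1$ has at least $\exp(c\,d^{4/7})/|G|$ vertices. Another consequence concerns graph coloring. Lov\'asz's theorem \cite{Lov}, in the form given in \cite{MZ}, states that $\chi(H)\geq \ind(B(H))+2$, where $B(H)$ is the box complex of the graph $H$.

\begin{corollary}\label{cor: graphs}
If $H$ is a triangle-free graph with $N$ vertices and at least one edge, then $\ind(B(H))=O((\log N)^{7/4})$.
\end{corollary}

The proof of Theorem \ref{thm: index} has two independent parts. In Section \ref{sec: topology} we convert a large index into a symmetric random edge whose endpoints share little information and which expands all small sets. The idea of bounding the index by Morse theory and a trace estimate for a Hessian comes from \cite{FHM}. We apply it to the value function of a martingale control problem. This problem is modelled on the stochastic description of mean curvature flow by Soner and Touzi \cite{ST}, and its analysis is in the spirit of localization schemes \cite{CE}.

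In Section \ref{sec: closing} we prove that three copies of such a random edge close up to a path from some vertex $v$ to $gv$. Here we use the sifting and positivity arguments of Kelley and Meka \cite{KM}, in the graph form of Kelley, Lovett and Meka \cite{KLM}. These arguments require pseudorandom graphs, and our graph need not be one. The main difficulty is to pass to pseudorandom pieces of two sides of the triangle without losing the third side. We do this by minimizing an entropy functional, a strategy used in \cite{GGMT}, together with the idea of conditioning on extra samples to remove correlations \cite{RT}.

\section{Definitions}\label{sec: def}

All simplicial complexes are finite, and $f_0$ is the number of vertices. We identify the realization $|\Gamma|$ of a complex $\Gamma$ on the vertex set $V$ with the set of probability vectors on $V$ whose support is a face. The statement $\{u,v\}\in\Gamma$ allows $u=v$.

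Let $G$ be a nontrivial finite group. A \emph{free $G$-complex} is a nonempty complex $\Gamma$ with a simplicial action of $G$ that is free on $|\Gamma|$. Its \emph{index} $\ind(\Gamma)$ is the least dimension of a free $G$-CW complex that receives an equivariant map from $|\Gamma|$. For $G=\Z/2$ this is the usual $\Z/2$-index. If $|\Gamma|$ is a $d$-sphere, then $\ind(\Gamma)=d$ by Dold's version of the Borsuk--Ulam theorem \cite{Dold}. The \emph{displacement} of $\Gamma$ is the least graph distance between $v$ and $gv$, over all $v\in V$ and $g\neq1$.

\begin{lemma}\label{lem: cover}
Let $\Delta$ be a triangulation of $\R P^d$ which is flag or, more generally, has no non-contractible $3$-cycle. Then its spherical double cover is a free $\Z/2$-complex with $2f_0(\Delta)$ vertices, index $d$ and displacement at least $4$.
\end{lemma}
\begin{proof}
A path between antipodal vertices projects to a non-contractible closed edge path. In a simplicial complex such a path has length at least $3$, and in a flag complex every $3$-cycle bounds a face.
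\end{proof}

For a graph $H$ we use the box complex called $B_{\mathrm{edge}}$ in \cite{MZ}, and denote it by $B(H)$. Its vertices are the ordered pairs $(x,y)$ of adjacent vertices of $H$. A set of pairs is a face if $x$ is adjacent to $y'$ for any two members $(x,y)$, $(x',y')$. The involution $(x,y)\mapsto(y,x)$ makes $B(H)$ a free $\Z/2$-complex.

All random variables below take finitely many values, and logarithms are natural. We write $D(\mu\|\nu)$ for relative entropy, $\I(a;b)$ for mutual information, and $\|\mu-\nu\|=\frac12\sum_x|\mu(x)-\nu(x)|$ for total variation distance. The notation $z-a-b$ means that $z$ and $b$ are conditionally independent given $a$. We use freely the chain rule, the data processing inequality, Pinsker's inequality and the bound of relative entropy by $\chi^2$-divergence; see \cite{CT}. We also need the standard facts
\begin{gather}
D(\mu\|\nu)\geq \E_\mu h-\log\E_\nu e^h\quad\text{for every function }h,\label{eq: DV}\\
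\I(a;b)-\I(a;b\mid w)=\I(w;a)+\I(w;b)-\I(w;a,b),\label{eq: sym}\\
\I(a;b\mid w)=\I(a;b)-\I(w;b)\quad\text{if } w-a-b.\label{eq: markov}
\end{gather}
If $(a,b)$ has law $\rho$ with marginals $\mu,\nu$, then for $J>0$
\begin{equation}\label{eq: tail}
\rho\{(x,y):\rho(x,y)>e^J\mu(x)\nu(y)\}\leq \frac{\I(a;b)+1}{J}.
\end{equation}
Indeed, the negative part of $\log(\rho/\mu\nu)$ has $\rho$-expectation at most $1/e$, so Markov's inequality applies to the positive part.

The next definition links the two halves of the proof.

\begin{definition}\label{def: mixing}
A pair $(a,b)$ of $V$-valued random variables is \emph{$\tau$-mixing} if it has the same law as $(b,a)$ and every random variable $z$ with $z-a-b$ satisfies
$$\|\mathrm{law}(z,b)-\mathrm{law}(z)\otimes\mathrm{law}(b)\|\leq\sqrt{\tau\,\I(z;a)}.$$
In words, much less than $1/\tau$ units of information about one endpoint say almost nothing about the other. The common law of $a$ and $b$ is the \emph{marginal} of the pair.
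\end{definition}

\begin{example}
Two independent samples from one distribution form a $0$-mixing pair. A uniformly random oriented edge of a bipartite graph is not $\tau$-mixing for $\tau<1/4$, as we see by letting $z$ be the side containing $a$.
\end{example}

\section{From a complex of large index to a mixing pair}\label{sec: topology}

The goal of this section is the following statement.

\begin{proposition}\label{prop: mixing}
Let $\Gamma$ be a free $G$-complex on a set $V$ of $n$ vertices, with $\ind(\Gamma)\geq d\geq1$. Let $0<\varepsilon<1$ and assume that
$$\tau:=\frac{9\log n}{\varepsilon d}\leq\frac1{10}.$$
Then there are $g\in G\setminus\{1\}$ and a $\tau$-mixing pair $(a,b)$ with $g$-invariant marginal such that
$$\Pr(\{a,b\}\notin\Gamma)\leq\varepsilon\qquad\text{and}\qquad \I(a;b)\leq 11\tau\log n.$$
\end{proposition}

We will find a short martingale of probability vectors that starts at a $g$-invariant vector and ends close to $\Gamma$. The vertices $a$ and $b$ will be two samples from its final value. Throughout this section $\Gamma,d,\varepsilon,\tau$ are as in the proposition.

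\subsection{Walks in the simplex}
Let $\cP$ be the simplex of probability vectors on $V$ and let $\cP^\circ$ be its relative interior. For $f:V\to\R$ write $\langle f\rangle_p=\sum_u f(u)p(u)$. Products of vectors are taken pointwise.

\begin{definition}
A \emph{step} at $p\in\cP^\circ$ is a random function $\xi:V\to[-\tau,\tau]$ such that $\E\,\xi(u)=0$ for every $u$, and $\langle\xi\rangle_p=0$ always. It leads to the random point $p(1+\xi)\in\cP^\circ$. Its \emph{duration} is the least $\theta\geq0$ such that
$$\E\,\langle f\xi\rangle_p^2\leq\theta\,\langle f^2\rangle_p\quad\text{for all }f:V\to\R.$$
A \emph{walk} from $p$ is a finite rooted tree whose nodes carry states in $\cP^\circ$, with state $p$ at the root. Each internal node carries a step at its state, and its children correspond to the outcomes of this step.
\end{definition}

Following the steps from the root, we reach a random leaf. We write $p_*$ for its state and $\Theta$ for the sum of the durations along the way. The successive states form a martingale.

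\begin{lemma}\label{lem: walk}
Consider a walk from $q$ in which always $\Theta\leq\tau$. Given the leaf, let $a$ and $b$ be independent samples from $p_*$. Then $(a,b)$ is a $\tau$-mixing pair with marginal $q$, and $\I(a;b)\leq11\tau\log n$.
\end{lemma}
\begin{proof}
Symmetry and the assertion about the marginal are clear. Let $\ell$ be the leaf.

\emph{Mixing.} For $|f|\leq1$ put $X_f=\langle f\rangle_{p_*}-\langle f\rangle_q$. This is a sum of martingale increments $\langle f\xi\rangle_p$. Each is bounded by $\tau$ and has conditional variance at most the duration of its step. Since $e^x\leq1+x+x^2$ for $|x|\leq1$, we have $\E\exp(\lambda X_f-\lambda^2\Theta)\leq1$ for $0<\lambda\leq1/\tau$. Hence $\E e^{\lambda X_f}\leq e^{\lambda^2\tau}$.

Let $z-a-b$. We may generate $z$ from $a$ alone, so that $z-a-(\ell,b)$. Let $f_z$ be the sign of $\mathrm{law}(b\mid z)-q$. The distance in Definition \ref{def: mixing} equals $\frac12\E X_{f_z}$. Applying \eqref{eq: DV} to the law of $\ell$ given $z$, and averaging over $z$, we get
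$$\lambda\,\E X_{f_z}\leq \I(z;\ell)+\lambda^2\tau\leq\I(z;a)+\lambda^2\tau.$$
If $0<\I(z;a)\leq1/\tau$, the choice $\lambda=\sqrt{\I(z;a)/\tau}$ gives the required bound. The other cases are trivial.

\emph{Mutual information.} Fix an internal node with state $p$ and step $\xi$. Until the last paragraph we condition on passing through this node. Let $p_j$ and $\theta_j$ be the states and durations from this node on, and let $\pi$ be the law of $(a,b)$. If $\langle f\rangle_p=0$, then orthogonality of martingale increments gives
\begin{equation}\label{eq: spectral}
\begin{split}
\E_\pi f(a)f(b)=\E\langle f\rangle_{p_*}^2&\leq\E\sum_j\theta_j\langle f^2\rangle_{p_j}\\
&=\E\Big[\Big(\sum_j\theta_j\Big)\langle f^2\rangle_{p_*}\Big]\leq\tau\langle f^2\rangle_p.
\end{split}
\end{equation}
Put $A=\E\langle\xi^2\rangle_p$. We have $\I(\xi;a)=\E\langle(1+\xi)\log(1+\xi)-\xi\rangle_p$, so Taylor's formula yields
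$$\frac{A}{2(1+\tau)}\leq\I(\xi;a)\leq\frac{A}{2(1-\tau)}.$$
Now fix a value $f$ of $\xi$ and put $h=f(a)+f(b)$. Given $\xi=f$, the mean of $h$ is $2\langle f^2\rangle_p$. Under $\pi$ its mean is $0$, and its second moment is at most $2(1+\tau)\langle f^2\rangle_p$ by \eqref{eq: spectral}. As $|h|\leq2\tau$, it follows that
$$\log\E_\pi e^h\leq\tfrac12e^{2\tau}\E_\pi h^2\leq e^{3\tau}\langle f^2\rangle_p.$$
By \eqref{eq: DV} we obtain $\I(\xi;a,b)\geq(2-e^{3\tau})A$. Therefore \eqref{eq: sym} and $\tau\leq1/10$ give
$$\I(a;b)-\I(a;b\mid\xi)\leq\Big(\frac1{1-\tau}-2+e^{3\tau}\Big)A\leq5\tau A\leq11\tau\,\I(\xi;a).$$

Multiply this inequality by the probability of the node, and sum over all internal nodes. The left side telescopes to $\I(a;b)-\I(a;b\mid\ell)=\I(a;b)$. By the chain rule the right side sums to $11\tau\,\I(\ell;a)\leq11\tau\log n$.
\end{proof}

\subsection{The value function}
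For $p\in\cP$ let
$$\varphi(p)=\sum_{u,v:\ \{u,v\}\notin\Gamma}p(u)p(v).$$
This function vanishes on $|\Gamma|$. For $p\in\cP^\circ$ define
$$\Phi(p)=\inf\ \E\big[\varphi(p_*)+\Theta/\tau\big],$$
where the infimum is over all walks from $p$. Then $\Phi$ is $G$-invariant and $0\leq\Phi\leq\varphi\leq1$. By concatenating walks we see that every step $\xi$ at $p$ of duration at most $\theta$ satisfies
\begin{equation}\label{eq: dpp}
\Phi(p)\leq\theta/\tau+\E\,\Phi(p(1+\xi)).
\end{equation}

\begin{lemma}\label{lem: shift}
Let $y\in\cP$, $0\leq s<1$, and write $\tilde p=(1-s)p+sy$. The map $p\mapsto\tilde p$ takes steps to steps without increasing their duration. Moreover $\varphi(\tilde p)\leq\varphi(p)+2s$ on $\cP$ and $\Phi(\tilde p)\leq\Phi(p)+2s$ on $\cP^\circ$. The function $\Phi$ is continuous.
\end{lemma}
\begin{proof}
Given a step $\xi$ at $p$, put $\tilde\xi=(1-s)p\xi/\tilde p$. Then $|\tilde\xi|\leq|\xi|$ and $\tilde p(1+\tilde\xi)=(1-s)p(1+\xi)+sy$. We also have $\langle f\tilde\xi\rangle_{\tilde p}=(1-s)\langle f\xi\rangle_p$ and $\langle f^2\rangle_{\tilde p}\geq(1-s)\langle f^2\rangle_p$. This proves the first claim. Next, $\varphi(\tilde p)\leq\varphi(p)+1-(1-s)^2$. Applying the map to all states of a walk gives the bound for $\Phi$. Finally, if $p'\geq(1-s)p$ and $p\geq(1-s)p'$, then each of $p,p'$ is the image of the other under such a map, so $|\Phi(p)-\Phi(p')|\leq2s$.
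\end{proof}

Put $s=\varepsilon/(20|G|)$. Choose a $G$-invariant probability measure $\sigma$ with a smooth density of compact support in $\cP^\circ$, and define
$$\Psi(p)=\int\Phi((1-s)p+sy)\,d\sigma(y).$$
After a change of variables this is a convolution with a smooth kernel, so $\Psi$ is smooth on $\cP^\circ$. It is $G$-invariant. By Lemma \ref{lem: shift} we have $0\leq\Psi\leq\varphi+2s$, and \eqref{eq: dpp} holds with $\Psi$ in place of $\Phi$. Tangent vectors at $p$ will be written as $pf$ with $\langle f\rangle_p=0$, and Hessians refer to the affine structure of $\cP$.

\begin{lemma}\label{lem: trace}
Let $p\in\cP^\circ$ and let $f_1,\dots,f_k$ be orthonormal functions of mean zero in $L^2(p)$. Then
$$\sum_{i=1}^k\nabla^2\Psi_p(pf_i,pf_i)\geq-\frac2\tau.$$
\end{lemma}
\begin{proof}
For small $h>0$, let $\xi$ be uniformly distributed on the $2k$ functions $\pm hf_i$. By Bessel's inequality this is a step of duration at most $h^2/k$. Inequality \eqref{eq: dpp} for $\Psi$ gives
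$$0\leq\frac{h^2}{k\tau}+\frac{h^2}{2k}\sum_{i=1}^k\nabla^2\Psi_p(pf_i,pf_i)+o(h^2).\qedhere$$
\end{proof}

\subsection{A symmetric starting point}
This is the only place where the index is used.

\begin{lemma}\label{lem: fixed}
There are $g\neq1$ and $q\in\cP^\circ$ with $gq=q$ and $\Phi(q)\leq\varepsilon/2$.
\end{lemma}
\begin{proof}
Put $\beta=\varepsilon/(4\log n)$ and $\kappa=s/(n\log(n/s))$. Consider the smooth $G$-invariant function
$$F(p)=\Psi(p)+\beta\sum_up(u)\log p(u)-\kappa\sum_u\log p(u)$$
on $\cP^\circ$. Its second term lies in $[-\varepsilon/4,0]$. Its third term is positive and tends to infinity at the boundary, so the sublevel sets of $F$ are compact. Let $e$ be the uniform vector. The equivariant map $\iota(x)=(1-s)x+se$ sends $|\Gamma|$ to $\cP^\circ$. On its image we have $\Psi\leq4s$, and the third term is at most $s$. Hence $F\circ\iota\leq5s$.

The third term is convex, so
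$$\nabla^2F_p(pf,pf)\geq\nabla^2\Psi_p(pf,pf)+\beta\langle f^2\rangle_p.$$
If $\nabla^2F_p$ is negative semidefinite on a subspace of dimension $k$, then Lemma \ref{lem: trace} gives $k\leq2/(\beta\tau)=8d/9$. Thus at every point $\nabla^2F$ is positive definite on a subspace of codimension less than $d$.

We claim that some $p$ with $F(p)\leq6s$ is fixed by an element $g\neq1$. Suppose not. Choose a regular value $r\in(5s,6s)$. Then $W=\{F\leq r\}$ is a compact manifold with boundary on which $G$ acts freely. The function $F$ descends to $W/G$. A $C^2$-small perturbation, supported away from the boundary, turns it into a Morse function. The property of the Hessian established above is $C^2$-open on the compact set $W$, so all critical points have index less than $d$. By Morse theory \cite{Mil}, $W/G$ is homotopy equivalent to a CW complex of dimension less than $d$. Passing to the associated $G$-coverings, we get an equivariant map from $W$ to a free $G$-CW complex of dimension less than $d$. Its composition with $\iota$ contradicts $\ind(\Gamma)\geq d$. This proves the claim.

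For this point $p$ we have $\Psi(p)\leq6s+\varepsilon/4$. Hence there is $y\in\cP^\circ$ such that $p'=(1-s)p+sy$ satisfies $\Phi(p')\leq6s+\varepsilon/4$. Let $j$ be the order of $g$ and put
$$q=\frac{p'+s(gy+\dots+g^{j-1}y)}{1+(j-1)s}.$$
Then $gq=q$. Lemma \ref{lem: shift} gives $\Phi(q)\leq6s+\varepsilon/4+2|G|s\leq\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: mixing}]
Take $g$ and $q$ from Lemma \ref{lem: fixed}, and a walk from $q$ with $\E[\varphi(p_*)+\Theta/\tau]\leq\varepsilon$. Stop it whenever the next step would bring the total duration above $\tau$. On a path that has been shortened, the original value of $\Theta/\tau$ exceeds $1$, while $\varphi\leq1$ at the new leaf. The stopped walk therefore has $\Theta\leq\tau$ always and $\E\varphi(p_*)\leq\varepsilon$. Apply Lemma \ref{lem: walk} and note that $\Pr(\{a,b\}\notin\Gamma)=\E\varphi(p_*)$.
\end{proof}

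\begin{remark}
If $d$ is a large multiple of $(\log n)^2$, then Pinsker's inequality shows that $a$ and $b$ are almost independent. Then $\{a,b\}$ and $\{ga,b\}$ are both faces with positive probability, so the displacement is at most $2$. This recovers the lower bound of Theorem \ref{thm: known}. In the range relevant to Theorem \ref{thm: main}, the bound on $\I(a;b)$ is a power of $d$, and this argument gives nothing.
\end{remark}

\section{Closing the triangle}\label{sec: closing}

There is no topology in the next statement.

\begin{proposition}\label{prop: triangle}
There is an absolute constant $\delta\in(0,1/10)$ with the following property. Let $g$ be a permutation of a finite set $V$, and let $(a,b)$ be a $\tau$-mixing pair on $V$ with $g$-invariant marginal. Suppose that for some $K\geq1$
$$\I(a;b)\leq K\qquad\text{and}\qquad\tau K^3\leq\delta^3.$$
If $E\subseteq V\times V$ satisfies $\Pr((a,b)\in E)\geq1-\delta$, then there are $u,v,w\in V$ such that $(u,v)$, $(w,v)$ and $(gu,w)$ all belong to $E$.
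\end{proposition}

We treat $\delta$ as a small parameter to be fixed at the end. Constants implied by $O(\cdot)$ are absolute and do not depend on $\delta$. Set
$$\gamma=\frac1{100},\qquad J=\frac K\delta,\qquad k\in[2J,4J]\text{ an even integer},\qquad\alpha=\frac{\gamma}{4kJ}.$$

\subsection{Regular sets}
In this subsection $\rho$ is an arbitrary probability measure on $V\times V$, with marginals $\mu$ and $\nu$. For a probability measure $\zeta$ on $\supp\rho$ with marginals $\zeta_1,\zeta_2$, put
$$\Lambda(\zeta)=(1-\alpha)D(\zeta_1\|\mu)+\tfrac12D(\zeta_2\|\nu)-D(\zeta\|\rho).$$
This is the entropy functional dual to a hypercontractive inequality; compare \cite{AG}. Let $(x,y)$ have law $\rho$ and define
$$\gain(\rho)=\sup_w\Big[\I(x;y)-\I(x;y\mid w)-\alpha\I(w;x)-\tfrac12\I(w;y)\Big],$$
where $w$ ranges over all random variables jointly distributed with $(x,y)$. By \eqref{eq: sym}, the bracket is the average over $w$ of $\Lambda(\mathrm{law}(x,y\mid w))$.

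\begin{definition}
A set $S\subseteq\supp\rho$ is \emph{regular} for $\rho$ if
\begin{itemize}
\item[i.] $\rho(x,y)\leq e^J\mu(x)\nu(y)$ for all $(x,y)\in S$;
\item[ii.] $\Lambda(\zeta)<\gamma$ for every probability measure $\zeta$ supported in $S$.
\end{itemize}
The \emph{core} of $S$ is the set of $x\in\supp\mu$ with $\sum_{y:(x,y)\in S}\rho(x,y)\geq e^{-\gamma}\mu(x)$.
\end{definition}

Subsets of regular sets are regular. By Markov's inequality, the complement of the core has $\mu$-measure $O(1-\rho(S))$.

\begin{lemma}\label{lem: prune}
There is a regular set $S$ with
$$1-\rho(S)\leq\frac{8\gain(\rho)}{\gamma^2}+\frac{\I(x;y)+1}{J}.$$
\end{lemma}
\begin{proof}
The measures $\zeta$ with $\Lambda(\zeta)\geq\gamma$ form a compact set. Among the nonnegative finite combinations $\eta=\sum_jc_j\zeta_j$ of them that satisfy $\eta\leq\rho$, choose one of largest total mass $m$. Let $Z$ be the set of points of $\supp\rho$ where $\eta=\rho$. Then $\rho(Z)\leq m$. By maximality, condition ii holds for $\supp\rho\setminus Z$.

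To bound $m$, put $r=\gamma/4$ and write $\rho=\sum_jrc_j\zeta_j+(1-rm)\rho_0$. The function $\eta/\rho$ takes values in $[0,1]$ and has $\rho$-mean $m$, so its variance is at most $m$. Hence
$$-\Lambda(\rho_0)\leq D(\rho_0\|\rho)\leq\chi^2(\rho_0\|\rho)\leq\frac{r^2m}{(1-rm)^2}.$$
Let $w$ be the label of the component in this decomposition of $\rho$. We get
$$\gain(\rho)\geq rm\gamma-\frac{r^2m}{1-rm}\geq rm\gamma-2r^2m=\frac{m\gamma^2}8.$$
Remove from $\supp\rho$ the set $Z$ and the pairs violating condition i, and use \eqref{eq: tail}.
\end{proof}

Given a regular set $S$, put $T_x(y)=\rho(x,y)/(\mu(x)\nu(y))$ for $(x,y)\in S$, and $T_x(y)=0$ otherwise. Inner products and norms are taken in $L^2(\nu)$ and its tensor powers. The next two lemmas adapt the sifting and positivity arguments of \cite{KM} and \cite[Section 4]{KLM}.

\begin{lemma}\label{lem: sift}
If $x,x'$ are independent with law $\mu$, then $\E\langle T_x,T_{x'}\rangle^{4k}\leq e^{16\gamma k}$.
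\end{lemma}
\begin{proof}
For $f\geq0$ write $Tf=\E_x[f(x)T_x]$. We first show that
\begin{equation}\label{eq: hyper}
\|Tf\|^2\leq e^{2\gamma}(\max f)^{2\alpha}(\E_\mu f)^{2-2\alpha}.
\end{equation}
By homogeneity assume that $\E_\mu f=1$. Put $h=Tf$ and $R=\|h\|^2$. We may assume $R>0$. Consider the probability measure
$$\zeta(x,y)=R^{-1}f(x)h(y)T_x(y)\mu(x)\nu(y),$$
which is supported in $S$ and has second marginal $h^2\nu/R$. We have
\begin{align*}
D(\zeta\|\rho)&=\E_\zeta\log f+\E_\zeta\log h-\log R,\\
D(\zeta_2\|\nu)&=2\,\E_\zeta\log h-\log R,\\
D(\zeta_1\|\mu)&\geq\E_\zeta\log f,
\end{align*}
the last by \eqref{eq: DV}. Thus $\gamma>\Lambda(\zeta)\geq\frac12\log R-\alpha\log\max f$, which is \eqref{eq: hyper}.

Now let $M_j=\E\langle T_x,T_{x'}\rangle^j$. For $\mathbf y=(y_1,\dots,y_j)$ with law $\nu^{\otimes j}$, put $f_{\mathbf y}(x)=\prod_iT_x(y_i)$. Then
$$M_j=\E_{\mathbf y}(\E_\mu f_{\mathbf y})^2\qquad\text{and}\qquad M_{j+1}=\E_{\mathbf y}\|Tf_{\mathbf y}\|^2.$$
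For $j<4k$ we have $(\max f_{\mathbf y})^{2\alpha}\leq e^{2\alpha jJ}\leq e^{2\gamma}$. So \eqref{eq: hyper} and Jensen's inequality give $M_{j+1}\leq e^{4\gamma}M_j^{1-\alpha}$. Since $M_0=1$, the lemma follows by induction.
\end{proof}

\begin{lemma}\label{lem: count}
Let $\rho,\rho'$ have first marginals $\mu,\mu'$ and the same second marginal $\nu$. Let $S,S'$ be regular for $\rho,\rho'$, with cores $A,A'$. Let $B$ be the set of $(x,x')\in A\times A'$ for which no $y$ satisfies $(x,y)\in S$ and $(x',y)\in S'$. Then $(\mu\otimes\mu')(B)\leq e^{-k}$.
\end{lemma}
\begin{proof}
For $x\in A$ put $f_x=T_x/\E_\nu T_x$, so that $\E_\nu f_x=1$ and $f_x\leq e^\gamma T_x$. Consider the tensors
$$U_j=\sum_{x\in A}\mu(x)(f_x-1)^{\otimes j}.$$
Since $\langle f_x,f_{x'}\rangle=1+\langle f_x-1,f_{x'}-1\rangle$, Lemma \ref{lem: sift} gives
$$\sum_{j=0}^{4k}\binom{4k}{j}\|U_j\|^2=\sum_{x,x'\in A}\mu(x)\mu(x')\langle f_x,f_{x'}\rangle^{4k}\leq e^{24\gamma k}.$$
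All terms on the left are nonnegative and $\binom{4k}k\geq4^k$. Hence $\|U_k\|^2\leq4^{-k}e^{24\gamma k}\leq e^{-k}$. Define $f'_{x'}$ and $U'_k$ in the same way from $\rho'$. For $(x,x')\in B$ we have $\langle f_x-1,f'_{x'}-1\rangle=-1$. As $k$ is even,
\begin{align*}
(\mu\otimes\mu')(B)&\leq\sum_{x\in A,\,x'\in A'}\mu(x)\mu'(x')\langle f_x-1,f'_{x'}-1\rangle^k\\
&=\langle U_k,U'_k\rangle\leq e^{-k}.\qedhere
\end{align*}
\end{proof}

\subsection{Conditioning two sides at once}
We return to the pair $(a,b)$ of Proposition \ref{prop: triangle}. Call a pair of random variables $(t,z)$, jointly distributed with $(a,b)$, \emph{admissible} if $t-b-a$. There is no restriction on $z$. An admissible pair defines a \emph{path law} $\bP$ of $(a,b,a',t,z,z')$: given $(b,t)$, let $(a',z')$ be a conditionally independent copy of $(a,z)$. Write $\omega=(t,z,z')$. Let $\rho_\omega$ and $\rho'_\omega$ be the laws of $(a,b)$ and $(a',b)$ given $\omega$. They have the same second marginal.

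The variable $z$ will reduce the gain of the side $(a,b)$, and $z'$ that of the side $(a',b)$. The shared variable $t$ will keep them from interfering with each other.

\begin{lemma}\label{lem: condition}
There is an admissible pair whose path law satisfies:
\begin{itemize}
\item[i.] $\I(t;b)\leq2K^2/\delta$, $\ \I(t,z;a)\leq K/\alpha$ and $\I(a;b\mid\omega)\leq K$;
\item[ii.] $\I(a,z;z'\mid t)\leq4\delta$;
\item[iii.] $\E_\omega\gain(\rho_\omega)\leq2\delta$.
\end{itemize}
The same bounds hold with $(a,z)$ and $(a',z')$ interchanged.
\end{lemma}
\begin{proof}
Put $\lambda=\delta/(2K)$. For admissible pairs define
$$\mathcal F(t,z)=\I(a;b\mid t,z)+\alpha\I(t,z;a)+\tfrac12\I(z;b\mid t)+\lambda\I(t;b).$$
Constant variables give $\mathcal F\leq K$. Choose $(t,z)$ with $\mathcal F(t,z)\leq K$ and $\mathcal F(t,z)\leq\inf\mathcal F+\delta$. In the path law, $z'$ is conditionally independent of $(a,z)$ given $(b,t)$. So \eqref{eq: markov} gives
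\begin{equation}\label{eq: two}
\begin{split}
\I(a;b\mid\omega)&=\I(a;b\mid t,z)-\I(a;z'\mid t,z),\\
\I(z;b\mid t,z')&=\I(z;b\mid t)-\I(z;z'\mid t).
\end{split}
\end{equation}
Part i follows from the first identity and $\mathcal F(t,z)\leq K$. We also have $\I(z';b\mid t)=\I(z;b\mid t)\leq2K$.

Let $w$ be any random variable jointly distributed with $(a,b,\omega)$, and put
$$Y(w)=\I(a;b\mid\omega)-\I(a;b\mid\omega,w)-\alpha\I(w;a\mid\omega)-\tfrac12\I(w;b\mid\omega).$$
The pair $((t,z'),(z,w))$ is admissible, because $(t,z')-b-a$. By the chain rule and \eqref{eq: two},
\begin{multline*}
\mathcal F((t,z'),(z,w))-\mathcal F(t,z)\\
=-(1-\alpha)\I(a;z'\mid t,z)-\tfrac12\I(z;z'\mid t)-Y(w)+\lambda\I(z';b\mid t).
\end{multline*}
The left side is at least $-\delta$, and the last term is at most $\delta$. Since $\alpha\leq1/2$, we conclude that
$$\tfrac12\I(a,z;z'\mid t)+Y(w)\leq2\delta.$$
A constant $w$ gives ii. The law of $w$ can be chosen separately for each value of $\omega$, so $\sup_wY(w)=\E_\omega\gain(\rho_\omega)$. This gives iii. The last assertion holds by the symmetry of $\bP$.
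\end{proof}

Fix this path law. For each $\omega$ apply Lemma \ref{lem: prune} to $\rho_\omega$ and $\rho'_\omega$, and intersect the resulting sets with $E$. We obtain regular sets $S_\omega,S'_\omega\subseteq E$, with cores $A_\omega,A'_\omega$. By Lemma \ref{lem: condition},
$$\bP\big((a,b)\notin S_\omega\big)\leq\frac{16\delta}{\gamma^2}+\frac{K+1}J+\delta=O(\delta),$$
and likewise for $(a',b)$. Hence
\begin{equation}\label{eq: cores}
\bP(a\notin A_\omega)+\bP(a'\notin A'_\omega)=O(\delta).
\end{equation}
Let $B_\omega\subseteq A_\omega\times A'_\omega$ be the exceptional set of Lemma \ref{lem: count}. It satisfies
\begin{equation}\label{eq: exceptional}
\sum_{(x,x')\in B_\omega}\bP(a=x\mid\omega)\,\bP(a'=x'\mid\omega)\leq e^{-k}.
\end{equation}

\subsection{The third side}
We now generate $\omega$ along the missing side of the triangle. Let $q$ be the marginal of $(a,b)$. Define a law $\bQ$ of $(a,a',\omega)$ as follows:
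\begin{itemize}
\item choose $(a,a')$ so that $(ga,a')$ has the law of the given mixing pair;
\item sample $t$ from $\bP(t\mid a)$;
\item sample $z$ from $\bP(z\mid a,t)$ and $z'$ from $\bP(z'\mid a',t)$, independently.
\end{itemize}
Conditional laws on events of probability zero are fixed arbitrarily. As $q$ is $g$-invariant, both $a$ and $a'$ have law $q$. Relabelling one coordinate affects neither mutual information nor the inequality of Definition \ref{def: mixing}. So that inequality holds for $(a,a')$ in both directions. Subscripts will denote marginals, and $\approx$ will mean that the total variation distance is $O(\sqrt\delta)$.

\begin{lemma}\label{lem: third}
We have $\bQ_{\omega,a}\approx\bP_{\omega,a}$ and $\bQ_{\omega,a'}\approx\bP_{\omega,a'}$. Moreover $\I(a;a'\mid\omega)\leq K$ under $\bQ$.
\end{lemma}
\begin{proof}
Since $1/\alpha\leq1600K^2/\delta^2$ and $\tau K^3\leq\delta^3$, Lemma \ref{lem: condition}(i) gives
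$$\tau\,\I(t;b)=O(\delta)\qquad\text{and}\qquad\tau\,\I(t,z;a)=O(\delta).$$
The first bound and mixing along $t-b-a$ show that
\begin{equation}\label{eq: t}
\bP_{t,a}=\bP_{t,a'}\approx\bP_t\otimes q.
\end{equation}
Under $\bQ$, the triple $(t,z,a)$ has the same law as under $\bP$, and $(t,z)-a-a'$. So the second bound, mixing and \eqref{eq: t} show that
$$\bQ_{t,z,a'}\approx\bP_{t,z}\otimes q\approx\bP(z\mid t)\,\bP(t,a').$$
Now sample $z'$ from $\bP(z'\mid a',t)$ on both sides. Using Pinsker's inequality and $\I(a',z';z\mid t)\leq4\delta$, we get
$$\bQ_{\omega,a'}\approx\bP(z\mid t)\,\bP(t,a',z')\approx\bP_{\omega,a'}.$$

Define $\bQ'$ like $\bQ$, except that $t$ is sampled from $\bP(t\mid a')$. The symmetric argument gives $\bQ'_{\omega,a}\approx\bP_{\omega,a}$. By \eqref{eq: t}, under both $\bQ$ and $\bQ'$ the law of $(a,a',t)$ is within $O(\sqrt\delta)$ of $\bQ_{a,a'}\otimes\bP_t$. The remaining variables are sampled by the same rule, so $\bQ\approx\bQ'$. Hence $\bQ_{\omega,a}\approx\bP_{\omega,a}$.

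Finally, under $\bQ$ we have $(t,z)-a-a'$, and given $(t,z)$ we have $z'-a'-a$. Two applications of \eqref{eq: markov} give $\I(a;a'\mid\omega)\leq\I(a;a')\leq K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: triangle}]
Let $\mathcal G$ be the set of outcomes $(\omega,a,a')$ in the support of $\bQ$ such that
\begin{itemize}
\item[i.] $(ga,a')\in E$, $\ a\in A_\omega$ and $a'\in A'_\omega$;
\item[ii.] $\bQ(\omega,a)\leq2\bP(\omega,a)$, $\ \bQ(\omega,a')\leq2\bP(\omega,a')$ and $\bP(\omega)\leq2\bQ(\omega)$;
\item[iii.] $\bQ(a,a'\mid\omega)\leq e^J\,\bQ(a\mid\omega)\,\bQ(a'\mid\omega)$.
\end{itemize}
Condition i fails with $\bQ$-probability $O(\sqrt\delta)$, by the hypothesis on $E$, by \eqref{eq: cores} and by Lemma \ref{lem: third}. So does ii, because any two laws satisfy $\mu\{\mu>2\nu\}\leq2\|\mu-\nu\|$ and $\mu\{\nu>2\mu\}\leq\|\mu-\nu\|$. By \eqref{eq: tail} and Lemma \ref{lem: third}, condition iii fails with probability at most $(K+1)/J\leq2\delta$. Thus $\bQ(\mathcal G)=1-O(\sqrt\delta)$.

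On $\mathcal G$, conditions ii and iii give
$$\bQ(\omega,a,a')\leq8e^J\,\bP(\omega)\,\bP(a\mid\omega)\,\bP(a'\mid\omega).$$
By \eqref{eq: exceptional}, the outcomes in $\mathcal G$ with $(a,a')\in B_\omega$ have total $\bQ$-probability at most $8e^{J-k}\leq8e^{-1/\delta}$. Hence, if $\delta$ is a sufficiently small absolute constant, some outcome in $\mathcal G$ has $(a,a')\notin B_\omega$. By the definition of $B_\omega$ there is $v$ with $(a,v)\in S_\omega\subseteq E$ and $(a',v)\in S'_\omega\subseteq E$. Take $u=a$ and $w=a'$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm: index}]
Put $L=\log n\geq\log2$ and $d=\ind(\Gamma)$. Suppose that $d>CL^{7/4}$. Let $\delta$ be the constant of Proposition \ref{prop: triangle}, and set
$$\tau=\frac{9L}{\delta d},\qquad K=\max\{1,11\tau L\}.$$
Then $\tau\leq9/(\delta CL^{3/4})$, and therefore
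$$\tau\leq\tau K^3\leq\tau+11^3\tau^4L^3\leq\frac9{\delta C(\log2)^{3/4}}+11^3\Big(\frac9{\delta C}\Big)^4.$$
For a sufficiently large absolute constant $C$, the right side is at most $\delta^3<1/10$. Proposition \ref{prop: mixing} with $\varepsilon=\delta$ then gives an element $g\neq1$ and a pair $(a,b)$ satisfying the hypotheses of Proposition \ref{prop: triangle}, with $E=\{(u,v):\{u,v\}\in\Gamma\}$. We obtain faces $\{u,v\}$, $\{v,w\}$ and $\{w,gu\}$. So $u$ and $gu$ are at distance at most $3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Lemma \ref{lem: cover} and Theorem \ref{thm: index},
$$d\leq C\big(\log(2f_0(\Delta))\big)^{7/4}\leq C\big(2\log f_0(\Delta)\big)^{7/4}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: graphs}]
Suppose that $(x,y),(x_1,y_1),(x_2,y_2),(y,x)$ is a sequence of vertices of $B(H)$ in which consecutive terms are equal or adjacent. Then $xy_1$, $y_1x_2$ and $x_2x$ are edges of $H$, and they form a triangle. So $B(H)$ has displacement at least $4$. It has fewer than $N^2$ vertices, and Theorem \ref{thm: index} applies.
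\end{proof}

\section{Open problems}

Let $m_{\mathrm{flag}}(d)$ be the least number of vertices in a flag triangulation of $\R P^d$. Theorem \ref{thm: main} shows that the exponent $1/2$ does not govern this number, but it does not identify the correct exponent.

\begin{problem}
Determine the limit of $\log\log m_{\mathrm{flag}}(d)/\log d$, if it exists.
\end{problem}

Our exponent comes from the cube in Proposition \ref{prop: triangle}. Sifting uses $O(K)$ samples, each of which reveals $O(K)$ units of information, and the functional of Lemma \ref{lem: condition} allows for $O(K)$ rounds of sifting. If $K^3$ could be replaced by $K^r$ with $r\geq1$, the same proof would give Theorem \ref{thm: main} with exponent $(r+1)/(2r+1)$.

\begin{question}
Does Proposition \ref{prop: triangle} hold with $K^{1+o(1)}$ in place of $K^3$? A positive answer would give $m_{\mathrm{flag}}(d)\geq\exp(d^{2/3-o(1)})$.
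\end{question}

Finally, we use flagness only to exclude non-contractible $3$-cycles, so our argument says nothing about simply connected manifolds.

\begin{question}
Is there $\eta>0$ such that, for large $d$, every flag triangulation of $\mathbb{C}P^d$ has at least $\exp(d^{1/2+\eta})$ vertices?
\end{question}

\end{document}
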